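\documentclass{amsart}

\usepackage{amssymb,amsmath,amsthm}
\usepackage{enumitem}
\usepackage{hyperref}

\newcommand{\mc}{\mathcal}
\newcommand{\ov}{\overline}
\newcommand{\co}{\colon\thinspace}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Stab}{\operatorname{Stab}}
\newcommand{\hA}{\widehat{A}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{claim*}{Claim}
\newtheorem{thmA}{Theorem}
\renewcommand{\thethmA}{\Alph{thmA}}
\newtheorem{corA}[thmA]{Corollary}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}
\title{Extending partial automorphisms by Dehn filling}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study finite structures whose language contains function symbols of arbitrary arity. The main result (Theorem \ref{t:main}) extends the partial automorphisms of such a structure to automorphisms of a larger finite structure, built from the given one by free amalgamation. This answers questions of Hubi\v{c}ka, Kone\v{c}n\'y and Ne\v{s}et\v{r}il. The proof rests on a result (Theorem \ref{t:cosets}) about finite quotients of virtually special hyperbolic groups, obtained with the Dehn filling method of Groves and Manning.
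\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Hrushovski \cite{Hru} proved that every finite graph sits inside a finite graph in which all of its partial automorphisms extend to automorphisms. This \emph{extension property for partial automorphisms} (EPPA) was a key step in the proof of the small index property for the random graph \cite{HHLS}. It has since become the standard route to ample generics, automatic continuity and amenability for automorphism groups of countable structures \cite{KR}.

For relational languages there is a general theory. Herwig and Lascar \cite{HL} showed how to extend partial automorphisms while avoiding homomorphic images of finitely many given structures. By work of Hodkinson--Otto \cite{HO} and Siniora--Solecki \cite{SS}, every relational free amalgamation class has EPPA, even in a coherent form. Evans, Hubi\v{c}ka and Ne\v{s}et\v{r}il \cite{EHN} and Hubi\v{c}ka, Kone\v{c}n\'y and Ne\v{s}et\v{r}il \cite{HKN} carried this theory over to languages with \emph{unary} functions. The parallel theorems of structural Ramsey theory hold for functions of every arity \cite{HN,EHN}, and both \cite{EHN} and \cite{HKN} raise the problem of removing the restriction for EPPA. The concluding section of \cite{HKN} singles out two test cases: structures with one partial binary function, and partial Steiner triple systems with isomorphisms between closed subsystems. In this paper we remove the restriction.

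We use the conventions of \cite{HKN}. A function symbol $F$ of arity $r\ge 1$ is interpreted in a structure $A$ as a map from $A^r$ to the set of subsets of $A$. Partial functions are the case where all values have at most one element. By a \emph{tuple of $A$} we always mean a member of one of its relations, or a sequence $(x_1,\dots,x_r,y)$ with $y\in F(x_1,\dots,x_r)$. A \emph{substructure} is a subset closed under the functions, with the tuples it contains. An \emph{embedding} is an isomorphism onto a substructure, and a \emph{partial automorphism} is an isomorphism between two substructures.

A \emph{witness} for $A$ is a structure $B$ containing $A$ as a substructure, so that each partial automorphism $p$ of $A$ extends to some $\widetilde p\in\Aut(B)$. It is \emph{coherent} if the extensions can be chosen so that $\widetilde{qp}=\widetilde q\,\widetilde p$ whenever the image of $p$ is the domain of $q$. A class of finite structures has (coherent) EPPA if each member has a (coherent) witness in the class. A structure is the \emph{free amalgam} of two substructures if it is their union and each of its tuples lies in one of them. It is \emph{irreducible} if it is not the free amalgam of two proper substructures.

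Every finite structure $A$ has a witness $\hA$, usually infinite, made by gluing copies of $A$ along a tree (see Section \ref{s:free}). Our main result is that $\hA$ has good finite approximations.

\begin{thmA}\label{t:main}
Let $A$ be a finite structure with relations and functions of any arities, and let $n\ge1$. There is a finite coherent witness $B$ for $A$ so that
\begin{enumerate}
\item\label{i:irreducible} every irreducible substructure of $B$ is carried into $A$ by an automorphism of $B$; and
\item\label{i:local} every set of at most $n$ points of $B$, with the tuples it contains, is isomorphic to a subset of $\hA$.
\end{enumerate}
\end{thmA}

A \emph{free amalgamation class} is a class of finite structures closed under isomorphisms, substructures and free amalgams.

\begin{corA}\label{c:free}
Every free amalgamation class has coherent EPPA. In particular, this holds for finite structures with a partial binary function, and for finite partial Steiner triple systems with closed subsystems as substructures.
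\end{corA}

\begin{proof}
Let $A$ be in the class and let $B$ be given by Theorem \ref{t:main}. A substructure of $B$ either embeds in $A$ or is the free amalgam of two smaller substructures. By induction on size, all substructures of $B$ are in the class. The two examples are free amalgamation classes; in the second, the function sends two points of a triple to the third.
\end{proof}

We also obtain EPPA for some classical kinds of algebras, whose operations are defined everywhere. The proof is in Subsection \ref{ss:algebras}.

\begin{corA}\label{c:algebras}
Each of the following classes has coherent EPPA:
\begin{enumerate}
\item finite Steiner triple systems;
\item finite quasigroups;
\item all finite algebras in a given finite signature without constants.
\end{enumerate}
In each case the automorphism group of the Fra\"iss\'e limit is amenable and has ample generics, and hence has the small index property.
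\end{corA}

Conclusion \eqref{i:local} of Theorem \ref{t:main} lets us avoid configurations which are not irreducible. We give two instances, the first of which is a Herwig--Lascar theorem for arbitrary languages. Call an induced subgraph \emph{$r$--convex} if it contains every simple path of length at most $r$ between two of its vertices.

\begin{corA}\label{c:forbidden}
\leavevmode
\begin{enumerate}
\item\label{i:HL} Let $\mc F$ be a finite set of finite structures. If a finite structure has a witness which receives no homomorphism from a member of $\mc F$, then it has a finite coherent witness with this property.
\item\label{i:girth} Every finite graph $A$ of girth greater than $2r$ is an $r$--convex subgraph of a finite graph $B$ of girth greater than $2r$, so that all isomorphisms between $r$--convex subgraphs of $A$ extend to automorphisms of $B$.
\end{enumerate}
\end{corA}

We now explain where the difficulty lies. A virtually free group $G$ acts on $\hA$, and as in \cite{HL} we look for $B$ among the quotients of $\hA$ by finite-index normal subgroups. For relational structures it is enough to keep finitely many elements out of products of point stabilizers, and the Ribes--Zalesskii theorem \cite{RZ} does this. Now suppose that $F(a,b)=\{c\}$. For $F$ to remain single-valued, the images of the stabilizers in the finite quotient must satisfy $\ov{G_a}\cap\ov{G_b}\le\ov{G_c}$. This is a different sort of requirement. For instance, it can be lost on passing to a smaller normal subgroup.

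Groves and Manning \cite{GM} met the same sort of requirement for a hyperbolic group acting improperly on a CAT$(0)$ cube complex. Their idea is to make the action proper by a sequence of Dehn fillings. They write the local conditions needed in the quotient as statements about products of cosets \emph{with subsets deleted}, and they show that long fillings preserve such statements. The action of $G$ on $\hA$ is also cocompact and improper, with quasi-convex stabilizers, and we treat it in the same way. The statement we need is the following.

\begin{thmA}\label{t:cosets}
Let $G$ be hyperbolic and virtually special. Suppose given finitely many true statements of the form
\begin{equation}\tag{$\ast$}\label{eq:ineq}
1\notin p_1(Q_1\smallsetminus \Sigma_1)\cdots p_l(Q_l\smallsetminus \Sigma_l),
\end{equation}
where $p_j\in G$, the subgroups $Q_j$ are quasi-convex, and the $\Sigma_j\subseteq Q_j$ are arbitrary subsets. Then $G$ has a finite quotient in which each statement remains true when $p_j$, $Q_j$ and $\Sigma_j$ are replaced by their images.
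\end{thmA}

When all the $\Sigma_j$ are empty, this is due to Ribes and Zalesskii \cite{RZ} for free groups and follows from work of Minasyan \cite{Min} in general. The version for a single Dehn filling is \cite[Theorem 6.5]{GM}. We iterate it, using the induction on height introduced by Agol, Groves and Manning \cite{AGM09}.

\begin{remark}
The closest earlier work on the combinatorial side is that of Otto \cite{Otto1,Otto2} and Auinger--Bitterlich--Otto \cite{ABO}. They construct finite groups and groupoids with controlled coset intersections and without short coset cycles. Their applications include locally acyclic hypergraphs, the relational Herwig--Lascar theorem, and finite $F$--inverse covers. Our intermediate result on trees, Theorem \ref{t:faithful}, is of the same nature, and for free groups it can probably also be extracted from their work. To our knowledge such results have not been applied to functions of higher arity. Local control is also not the whole story, since irreducible structures with binary functions can be large and can look like trees locally. Conclusion \eqref{i:irreducible} of Theorem \ref{t:main} comes from a hierarchy, modeled on the one in the proof of \cite[Theorem D]{GM}: a first quotient provides the sets along which a second quotient is cut.
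\end{remark}

The paper is organized as follows. In Section \ref{s:free} we construct $G$ and $\hA$. In Section \ref{s:conditions} we give conditions on a normal subgroup of $G$ under which the quotient of $\hA$ has the required properties, and we prove Theorem \ref{t:main} and Corollary \ref{c:forbidden} assuming that these conditions can be met. In Section \ref{s:algebra} we express the conditions in the form \eqref{eq:ineq}. In Section \ref{s:filling}, which is independent of Sections \ref{s:free} and \ref{s:conditions}, we prove Theorem \ref{t:cosets}.

\subsection{Notation and conventions}
All symbols have positive arity, and the empty set is a substructure. A \emph{homomorphism} of structures sends tuples to tuples with the same symbol, so preimages of closed sets are closed. A bar denotes the image in whichever quotient is under discussion. Virtually special means virtually compact special in the sense of \cite{HW}. Such groups are residually finite, and they include the finitely generated virtually free groups. We often use the Helly property of trees: finitely many subtrees which meet pairwise have a common vertex.

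\subsection{Triple systems and quasigroups}\label{ss:algebras}

We regard a Steiner triple system as an algebra in which $xx=x$ and $xy$ is the third point of the triple through $x\neq y$. A quasigroup has a product and two divisions. A \emph{partial system} is, in the three cases of Corollary \ref{c:algebras} respectively, a set of $3$--element sets any two of which share at most one point; a set of ordered triples $(a,b,ab)$ in which any two coordinates determine the third; or a set with partial operations. It is classical that finite partial systems can be completed \cite{Evans,Treash}. We need completions which involve no choices.

\begin{lemma}\label{l:complete}
In each of the three cases, a partial system $P$ on a finite set $X$ is contained in a finite algebra $C(P)$ of the class, so that the action of $\Aut(P)$ on $X$ extends to an action on $C(P)$ by automorphisms.
\end{lemma}

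\begin{proof}
For triple systems, start with the nonzero vectors in the $\mathbb F_2$--vector space with basis $X$, and the triples $\{u,v,u+v\}$. For each $\{a,b,c\}\in P$, replace
\[ \{a,b,a+b\},\quad \{a,c,a+c\},\quad \{b,c,b+c\},\quad \{a+b,a+c,b+c\} \]
by
\[ \{a,b,c\},\quad \{a,a+b,a+c\},\quad \{b,a+b,b+c\},\quad \{c,a+c,b+c\}. \]
The two lists cover the same twelve pairs. The spans of distinct triples of $P$ share at most one nonzero vector, so the replacements do not interfere with each other.

For quasigroups, start with the addition table of the $\mathbb F_2$--vector space with basis $\{a_1,a_2,a_3\mid a\in X\}$. For $(a,b,c)\in P$ let $w=a_1+b_2+c_3$. The rows $a_1,a_1+w$ and the columns $b_2,b_2+w$ form a Latin subsquare, and we exchange its two symbols. Its cells are
\[ (a_1,b_2),\quad (a_1,a_1+c_3),\quad (b_2+c_3,b_2),\quad (b_2+c_3,a_1+c_3). \]
Each cell determines at least two of $a,b,c$, so distinct triples give disjoint subsquares. The result is a Latin square with the symbol $c_3$ in the cell $(a_1,b_2)$. Rename the columns and the symbols by linear maps which shift the indices cyclically, so that $a_1b_1=c_1$, and identify $a$ with $a_1$.

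For arbitrary algebras, let each operation return its first argument wherever it is undefined. All three constructions commute with $\Aut(P)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c:algebras}]
Let $A$ be in the class and let $B$ be given by Theorem \ref{t:main}. The substructure generated by a tuple of $B$ is irreducible, so every tuple lies in an automorphic image of $A$. These images are substructures, so all the operations of $B$ (including the divisions, for quasigroups) have at most one value. Thus $B$ determines a partial system, preserved by $\Aut(B)$, and $C(B)$ is a coherent witness for $A$.

EPPA implies that the automorphism group of the limit has an increasing sequence of compact subgroups with dense union \cite[Proposition 6.4]{KR}, so it is amenable. For ample generics we use the standard criterion \cite{HHLS}, \cite[Section 6]{KR}. It asks, in addition to EPPA, that any $B_1,B_2$ in the class with a common, possibly empty, subalgebra $A$ have an amalgam to which every pair of automorphisms preserving $A$ and agreeing on $A$ extends. The free amalgam $P$ of $B_1$ and $B_2$ over $A$ is a partial system, and $C(P)$ is such an amalgam. Ample generics imply the small index property \cite{KR}.
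\end{proof}

\section{The free extension}\label{s:free}

In this section we construct the witness $\hA$ for a finite structure $A$, which is fixed until the end of Section \ref{s:conditions}.

\subsection{The group and its tree}
For each isomorphism class $c$ of substructures of $A$, choose a representative $D_c$ and let $H_c=\Aut(D_c)$. For each substructure $D$ in the class $c$, choose an isomorphism $\theta_D\co D_c\to D$, taking the identity when $D=D_c$. Let $G$ be the free product of the groups $H_c$ and a free group with one generator $t_D$ for each $D$ which is not a representative. Set $t_{D_c}=1$. To a partial automorphism $p\co D\to D'$ we associate the element
\[ [p]=t_{D'}\,(\theta_{D'}^{-1}\,p\,\theta_D)\,t_D^{-1}\in G. \]
Then $[qp]=[q][p]$ whenever the image of $p$ is the domain of $q$.

Let $T$ be the graph with vertex set $G\sqcup\bigsqcup_c G/H_c$ and with an edge from $g$ to $gt_DH_c$ for each $g\in G$ and each substructure $D$, where $c$ is the class of $D$. This is the Bass--Serre tree of a graph of groups with one trivial vertex group, the vertex groups $H_c$, and a trivial edge group for each $D$. So $T$ is a locally finite tree, and $G$ acts on it without inversions, with finite stabilizers and with finite quotient.

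\subsection{The structure}
For $g\in G$ let $A_g=\{g\}\times A$. For a coset $w\in G/H_c$ let $A_w$ be the quotient of $w\times D_c$ by the relations $(gh,d)\sim(g,hd)$ for $h\in H_c$. This is a copy of $D_c$. The edge from $g$ to $w=gt_DH_c$ gives an embedding
\[ A_w\to A_g,\qquad (gt_D,d)\mapsto (g,\theta_D d). \]
Let $\hA$ be the union of the structures $A_v$, identified along these embeddings. Its tuples are the tuples of the $A_v$. The group $G$ acts on $\hA$ through the first coordinate, and we identify $A$ with $A_1$.

\begin{lemma}\label{l:free}
\leavevmode
\begin{enumerate}
\item Each $A_v$ is a substructure of $\hA$.
\item For $x\in\hA$, the vertices $v$ with $x\in A_v$ span a subtree $T_x$. It contains a given edge if and only if $x\in A_w$, where $w$ is the endpoint which is a coset.
\item The stabilizer of each point of $\hA$ is finitely generated.
\item The element $[p]$ extends $p$.
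\end{enumerate}
\end{lemma}

\begin{proof}
Build $\hA$ by adding the vertices of $T$ one at a time, keeping a subtree at each stage. Each step is a free amalgamation along a substructure, and both factors are substructures of the result. This gives the first two statements. The pairs $(x,v)$ with $x\in A_v$ fall into finitely many $G$--orbits. Hence $\Stab(x)$ acts properly and cocompactly on $T_x$, which gives the third. Finally, if $p\co D\to D'$ and $a\in D$, then with $h=\theta_{D'}^{-1}p\,\theta_D$ we have
\[ ([p],a)=(t_{D'}h,\theta_D^{-1}a)=(t_{D'},\theta_{D'}^{-1}pa)=(1,pa). \qedhere\]
\end{proof}

\section{Conditions for quotients to be witnesses}\label{s:conditions}

For a finite-index normal subgroup $K$ of $G$, let $B_K=K\backslash\hA$. Its tuples are the images of the tuples of $\hA$. This is a finite structure on which $G$ acts by automorphisms. To prove Theorem \ref{t:main} we must arrange three things: that $A$ embeds in $B_K$, that small subsets of $B_K$ lift to $\hA$, and that $B_K$ has no new irreducible substructures. Each of these depends on how subtrees of $T$ sit in the finite graph $K\backslash T$.

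\begin{definition}
A \emph{system of subtrees} is a $G$--invariant set $\mc T$ of nonempty subtrees of $T$, closed under nonempty intersections, so that each vertex lies in finitely many members. A normal subgroup $K$ is \emph{$n$--faithful} to $\mc T$ if the members of $\mc T$ and their images in $K\backslash T$ satisfy the following conditions.
\begin{enumerate}[label=(F\arabic*)]
\item\label{F1} Distinct $K$--translates of a member are disjoint.
\item\label{F2} If $S\cap S'\ne\emptyset$, then $\ov S\cap\ov{S'}=\ov{S\cap S'}$.
\item\label{F3} Images which meet pairwise have a common vertex.
\item\label{F4} If $4\le l\le n$ and $\ov{S_j}$ meets $\ov{S_{j+1}}$ for all $j\in\mathbb Z/l$, then $\ov{S_{j-1}}$ meets $\ov{S_{j+1}}$ for some $j$.
\end{enumerate}
\end{definition}

The next result is proved in Section \ref{s:algebra}.

\begin{theorem}\label{t:faithful}
Suppose that $G$ acts on a locally finite tree $T$ without inversions, with finite stabilizers and with finite quotient. Let $\mc T$ be a system of subtrees and let $n\ge1$. Every finite-index subgroup $G_0$ of $G$ contains a finite-index normal subgroup of $G$ which is $n$--faithful to $\mc T$.
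\end{theorem}

Let $\mc T_0$ be the set of nonempty intersections of one or more of the trees $T_x$. Since each $A_v$ is finite, this is a system of subtrees.

If $a$ and $ga$ are distinct points of $A$, then $g\notin\Stab(a)$. Finitely generated subgroups of virtually free groups are separable \cite{Hall}, so $G$ has a torsion-free finite-index normal subgroup $G_0$ which identifies no two points of $A$. By normality it identifies no two points of any $A_v$. \emph{Throughout this section, $K$ is a finite-index normal subgroup of $G$ contained in $G_0$.} Note that $\ov{T_x}$ depends only on $\ov x\in B_K$, and that $\ov x\in\ov{A_u}$ if and only if $\ov u\in\ov{T_x}$.

\subsection{Ensuring that $A$ embeds}

\begin{lemma}\label{l:embeds}
Suppose that $K$ satisfies \ref{F2} for $\mc T_0$, and let $u,v$ be vertices of $T$.
\begin{enumerate}
\item\label{i:move} If $X\subseteq A_v$ and $\ov X\subseteq\ov{A_u}$, then $X\subseteq A_{ku}$ for some $k\in K$.
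\item\label{i:embed} The map $A_u\to B_K$ is an embedding.
\end{enumerate}
In particular, $B_K$ is a coherent witness for $A$.
\end{lemma}

\begin{proof}
For \eqref{i:move} we may assume that $X\ne\emptyset$. The trees $T_x$ with $x\in X$ all contain $v$, so repeated use of \ref{F2} gives
\[ \ov u\in\bigcap_{x\in X}\ov{T_x}=\ov{\bigcap_{x\in X}T_x}. \]
Thus some $ku$ lies in all of these trees.

The map in \eqref{i:embed} is injective because $K\le G_0$. Consider a tuple in the graph of a function of $B_K$ whose arguments lie in $\ov{A_u}$. It is the image of a tuple $(x_1,\dots,x_r,y)$ of some $A_v$. By \eqref{i:move}, after translating by an element of $K$ we may assume that all the $x_i$ lie in $A_u$. Since $A_u$ is a substructure of $\hA$, the whole tuple is then a tuple of $A_u$. The argument for relations is the same. The last assertion follows from Lemma \ref{l:free}, taking $\widetilde p$ to be the automorphism induced by $[p]$.
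\end{proof}

\subsection{Ensuring that small subsets lift}

\begin{proposition}\label{p:lift}
Suppose that $K$ is $n$--faithful to $\mc T_0$, and that $X\subseteq B_K$ has at most $n$ points. Then $\hA\to B_K$ restricts to an isomorphism from some subset of $\hA$ onto $X$. Moreover, each subset of $X$ which lies in some $\ov{A_u}$ is lifted into some $A_v$.
\end{proposition}

\begin{proof}
Join two points of $X$ if their subgraphs $\ov{T_x}$ meet. By \ref{F4}, the resulting graph has no induced cycle of length greater than three. By Dirac's theorem \cite{Dirac}, we can order $X$ so that the earlier neighbors of each point are pairwise adjacent. We lift the points in this order, so that the lifts of adjacent points have trees which meet.

Let $z$ be the next point, and let $Y$ be the set of lifts of its earlier neighbors. By the Helly property, $Y$ lies in some $A_v$. By \ref{F3}, the set $\ov Y\cup\{z\}$ lies in some $\ov{A_u}$. Lemma \ref{l:embeds} gives $k\in K$ with $Y\subseteq A_{ku}$, and we take the lift of $z$ in $A_{ku}$.

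The last assertion now follows from the Helly property. In particular, the lift of a tuple contained in $X$ lies in some $A_v$, and it is a tuple there because $A_v\to B_K$ is an embedding. Conversely, tuples project to tuples.
\end{proof}

\subsection{Ensuring that the quotient has a hierarchy}

Here we use two subgroups. Fix a finite-index normal subgroup $K_0$ of $G$, contained in $G_0$, which satisfies \ref{F1} and \ref{F2} for $\mc T_0$. Let $\Gamma=K_0\backslash T$. Since $K_0$ is torsion-free, $T\to\Gamma$ is a covering map.

Let $\mc T_1$ be the set of all components of preimages of subgraphs of $\Gamma$. It is $G$--invariant because $K_0$ is normal, and each vertex lies in finitely many members because $\Gamma$ is finite. A nonempty intersection of two members is connected, so it is a component of the preimage of the intersection of two subgraphs. Thus $\mc T_1$ is a system of subtrees. By \ref{F1} it contains $\mc T_0$.

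\begin{proposition}\label{p:hierarchy}
Suppose that $K\le K_0$ satisfies \ref{F2} and \ref{F3} for $\mc T_1$. Then every irreducible substructure of $B_K$ lies in some $\ov{A_v}$.
\end{proposition}

\begin{proof}
Bars refer to quotients by $K$. For $S\in\mc T_1$ let
\[ B(S)=\bigcup_{v\in S}\ov{A_v}=\{\ov x\mid \ov{T_x}\cap\ov S\ne\emptyset\}. \]
The subgraphs $\ov{T_x}$ belonging to the points of a tuple have a common vertex. Therefore \ref{F3} gives the following.
\begin{equation}\tag{$\dagger$}\label{eq:gate}
\text{The points of a tuple which lie in $B(S)$ lie in a single $\ov{A_u}$ with $u\in S$.}
\end{equation}
Each $\ov{A_u}$ is closed by Lemma \ref{l:embeds}, so $B(S)$ is closed.

Let $I$ be an irreducible substructure. We have $I\subseteq B(T)$. Choose $S\in\mc T_1$ with $I\subseteq B(S)$ so that the image $\Lambda$ of $S$ in $\Gamma$ has as few edges as possible. If $\Lambda$ has no edges, then $S$ is a vertex and we are done. So assume that it has at least one.

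\begin{claim*}
If $e$ is an edge of $\Lambda$ and $\ov x\in I$, then the image of $T_x$ in $\Gamma$ contains $e$.
\end{claim*}

\begin{proof}
Let $D$ be the set of $\ov y\in B_K$ so that the image of $T_y$ in $\Gamma$ contains $e$. Lift $e$ to $T$, and let $w$ be the endpoint of the lift which is a coset. By Lemma \ref{l:free}, the set $D$ is the preimage, under the homomorphism $B_K\to B_{K_0}$, of the image of $A_w$. That image is closed by Lemma \ref{l:embeds} applied to $K_0$. Hence $D$ is closed.

Suppose that $\ov x\in I\smallsetminus D$, and choose the lift $x$ so that $T_x$ meets $S$. Remove from $S$ all open edges lying over $e$, and let $S'$ be a component of the result which meets $T_x$. Then $S'\in\mc T_1$, and its image in $\Gamma$ has fewer edges than $\Lambda$. Set
\[ I'=I\cap B(S'),\qquad J=I'\smallsetminus D,\qquad I''=I\smallsetminus J. \]
Then $I=I'\cup I''$. We have $I'\ne I$ by the choice of $S$, and $I''\ne I$ because $\ov x\in J$.

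Let $\ov y\in J$, with $y$ chosen so that $T_y$ meets $S'$. The tree $T_y\cap S$ has no edge over $e$, so it lies in $S'$. By \ref{F2}, we get $\ov{T_y}\cap\ov S\subseteq\ov{S'}$. By \eqref{eq:gate}, a tuple of $I$ containing $\ov y$ lies in some $\ov{A_u}$ with $u\in S$. Then $\ov u\in\ov{T_y}\cap\ov S\subseteq\ov{S'}$. Thus every tuple of $I$ which meets $J$ lies in $I'$, and of course every other tuple of $I$ lies in $I''$.

The set $I'$ is closed. To see that $I''$ is closed, suppose that a function takes a value in $J$ at arguments in $I''$. By the last paragraph the arguments lie in $I'\cap I''\subseteq D$. Since $D$ is closed, the value lies in $D$, which is disjoint from $J$. This is impossible.

So $I$ is the free amalgam of the proper substructures $I'$ and $I''$. This contradiction proves the claim.
\end{proof}

Now let $\ov x\in I$, with $T_x$ meeting $S$. By the claim, $S$ is contained in the union of the $K_0$--translates of $T_x$. Distinct translates are disjoint and $S$ is connected, so $S\subseteq T_x$. Therefore $I\subseteq\ov{A_v}$ for every vertex $v$ of $S$.
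\end{proof}

\subsection{Proofs of Theorem \ref{t:main} and Corollary \ref{c:forbidden}}

\begin{proof}[Proof of Theorem \ref{t:main}]
Apply Theorem \ref{t:faithful} to $\mc T_0$ and $G_0$ to obtain $K_0$. Apply it again, to $\mc T_1$ and $K_0$, to obtain an $n$--faithful subgroup $K$. Let $B=B_K$. Since $\mc T_0\subseteq\mc T_1$, Lemma \ref{l:embeds} shows that $B$ is a coherent witness, and Proposition \ref{p:lift} gives \eqref{i:local}. Each $A_v$ lies in a $G$--translate of $A$, so Proposition \ref{p:hierarchy} gives \eqref{i:irreducible}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c:forbidden}]
For \eqref{i:HL}, let $M$ be the given witness for $A$, and apply Theorem \ref{t:main} with $n$ larger than the size of each member of $\mc F$. A homomorphism from a member of $\mc F$ to $B$ gives one to $\hA$, so it suffices to find a homomorphism $\hA\to M$.

We define it on one $A_v$ at a time, moving outward in $T$ from the vertex $1$. On each $A_v$ it will have the form $\alpha j$, where $j\co A_v\to A$ is an embedding and $\alpha\in\Aut(M)$. To pass from $g\in G$ to an adjacent coset, restrict. To pass from a coset $w$ to an adjacent $g$, choose an isomorphism $j'\co A_g\to A$. Extend the partial automorphism $j\,(j'|_{A_w})^{-1}$ to $\beta\in\Aut(M)$, and use $\alpha\beta j'$.

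For \eqref{i:girth}, let $F(x,y)$ be the vertex set of the unique simple path of length at most $r$ from $x$ to $y$ in $A$, or the empty set if there is none. The partial automorphisms of the graph with this function added are exactly the isomorphisms between $r$--convex subgraphs.

We first show that each $A_v$ is $r$--convex in $\hA$. If not, there is a simple path $\gamma$, of length between $2$ and $r$, which meets some $A_v$ exactly in its endpoints. Choose $\gamma$ as short as possible. The trees of its interior points have connected union $U$, and $v\notin U$. Let $u$ be the vertex of $U$ closest to $v$, and let $u'$ be the previous vertex on the segment from $v$ to $u$. The trees of both endpoints of $\gamma$ contain $v$ and meet $U$, so they contain $u'$ and $u$. As $A_u$ also contains an interior point of $\gamma$, minimality gives $\gamma\subseteq A_u$. Since $A_u\not\subseteq A_{u'}$, the structure $A_u$ is a copy of $A$ with $A_{u'}$ as a substructure. Hence $\gamma\subseteq A_{u'}$, contrary to $u'\notin U$.

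Next, suppose that $\hA$ has a cycle of length at most $2r$. It lies in no $A_v$, so it has points $x,y$ with $T_x\cap T_y=\emptyset$. An edge of $T$ between these two trees gives a set $A_w$ which contains neither $x$ nor $y$, and which meets every path between them. The cycle therefore contains two edge-disjoint arcs with endpoints in $A_w$, one through $x$ and one through $y$. One of them has length at most $r$, which is a contradiction.

Now take $B$ as in the proof of Theorem \ref{t:main}, with $n=|A|+2r$. By Proposition \ref{p:lift}, a cycle of length at most $2r$ in $B$ would lift to $\hA$. The union of $A$ with a path of length at most $r$ also lifts, with $A$ going onto some $A_v$. So $B$ has girth greater than $2r$, and $A$ is $r$--convex in $B$.
\end{proof}

\section{Algebraic translation}\label{s:algebra}

In this section we deduce Theorem \ref{t:faithful} from Theorem \ref{t:cosets}.

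\begin{definition}
An \emph{inequation} is a true statement of the form \eqref{eq:ineq}. A quotient $G\to G/K$ \emph{preserves} it if
\[ 1\notin \ov{p_1}\,(\ov{Q_1}\smallsetminus\ov{\Sigma_1})\cdots \ov{p_l}\,(\ov{Q_l}\smallsetminus\ov{\Sigma_l}). \]
Equivalently, whenever $p_1t_1\cdots p_lt_l\in K$ with all $t_j\in Q_j$, some $t_j$ lies in $(K\cap Q_j)\Sigma_j$.
\end{definition}

Let $G$, $T$ and $\mc T$ be as in Theorem \ref{t:faithful}, and write $G_S$ for the stabilizer of $S\in\mc T$. There are finitely many orbits of vertices, and each vertex lies in finitely many members of $\mc T$. Hence there are finitely many $G$--orbits of pairs $(S,S')$ of members which meet. Fix a set $\mc M$ of representatives for these orbits. For the same reason, $G_S$ acts cocompactly on $S$. It is therefore finitely generated, and so quasi-convex in the virtually free group $G$.

We treat the conditions in turn.

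\begin{lemma}\label{l:pairs}
There are finitely many inequations so that, if $G\to G/K$ preserves them, then $K$ satisfies \ref{F1} and \ref{F2}.
\end{lemma}

\begin{proof}
Let $(S,S')\in\mc M$. The set of $g$ with $S\cap gS'\ne\emptyset$ is a finite union of double cosets $G_S\,p\,G_{S'}$. For each of these which does not contain $1$, we take the inequation $1\notin G_S\,p\,G_{S'}$. We also take
\[ 1\notin \bigl(G_S\smallsetminus (G_S\cap G_{S'})\bigr)\,G_{S'}. \]

Suppose that these are preserved, and that $S$ meets $kS'$ for some $k\in K$. By the inequations of the first kind, $k=hh'$ with $h\in G_S$ and $h'\in G_{S'}$. By the last one, there is $c\in G_S\cap G_{S'}$ so that $k_1=hc^{-1}$ lies in $K$. Then $k_1S=S$ and $k_1S'=kS'$. Since $K$ is normal, such a $k_1\in K$ exists for every pair of members which meet, and every $k\in K$ with $S\cap kS'\neq\emptyset$. Taking $S'=S$ gives \ref{F1}. In general $S\cap kS'=k_1(S\cap S')$, which gives \ref{F2}.
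\end{proof}

\begin{lemma}\label{l:triples}
There are finitely many inequations so that, if $G\to G/K$ preserves them, then $K$ satisfies \ref{F3}.
\end{lemma}

\begin{proof}
Let $(S,S')\in\mc M$. Let $U$ run over representatives for the finitely many $G_S$--orbits of members which meet $S$, and let $U'$ run over representatives for the $G_{S'}$--orbits of members which meet $S'$. Whenever $U$ and $U'$ are in the same $G$--orbit, choose $p$ with $pU'=U$, and let
\[ \Sigma=\{t\in G_S\mid tU\cap S'\ne\emptyset\}. \]
If $tuph=1$ with $t\in G_S$, $u\in G_U$ and $h\in G_{S'}$, then $tU=h^{-1}U'$ meets $S'$. So we have the inequation
\[ 1\notin (G_S\smallsetminus\Sigma)\,G_U\,p\,G_{S'}. \]

Suppose that these are preserved, and that $V\in\mc T$ has image meeting both $\ov S$ and $\ov{S'}$. After translating $V$ by an element of $K$, we have $V=tU$ and $kV=h^{-1}U'$ for some $U,U'$ as above, $t\in G_S$, $h\in G_{S'}$ and $k\in K$. The element $u=(kt)^{-1}h^{-1}p^{-1}$ stabilizes $U$, and $tuph=k^{-1}\in K$. Hence $k't\in\Sigma$ for some $k'\in K\cap G_S$. The tree $k'V$ then meets both $S$ and $S'$, so it meets $S\cap S'$. Thus $\ov V$ meets $\ov{S\cap S'}$. By normality this holds for every pair $(S,S')$ which meet.

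Given images which meet pairwise, lift two of them to members $S,S'$ which meet, and replace those two images by $\ov{S\cap S'}$. The new collection is smaller and still meets pairwise, so \ref{F3} follows by induction.
\end{proof}

\begin{lemma}\label{l:cycles}
For each $n$ there are finitely many inequations so that, if $G\to G/K$ preserves them, then $K$ satisfies \ref{F4}.
\end{lemma}

\begin{proof}
We first note that the conclusion of \ref{F4} holds in $T$. Suppose that $S_j$ meets $S_{j+1}$ for all $j\in\mathbb Z/l$. Choose a root of $T$, and let $S_j$ be farthest from it. Then both $S_{j-1}$ and $S_{j+1}$ contain the vertex of $S_j$ closest to the root.

Choose representatives for the $G$--orbits in $\mc T$. There is a finite set $\mc E$ of triples $(R,p,R')$, where $R,R'$ are representatives and $R$ meets $pR'$, so that every pair of members which meet is a translate of some $(R,pR')$. For $4\le l\le n$ and each cyclic sequence of triples $(R_{j-1},p_j,R_j)\in\mc E$, indexed by $j\in\mathbb Z/l$, let
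\[ Q_j=G_{R_j},\qquad \Sigma_j=\{t\in Q_j\mid R_{j-1}\cap p_j\,t\,p_{j+1}R_{j+1}\ne\emptyset\}. \]
Suppose that $p_1t_1\cdots p_lt_l=1$ with $t_j\in Q_j$. Then consecutive trees in the cyclic sequence $S_j=p_1t_1\cdots p_jt_jR_j$ meet, and $S_{j-1}$ meets $S_{j+1}$ exactly when $t_j\in\Sigma_j$. By the first paragraph, \eqref{eq:ineq} holds for these data.

Suppose that these inequations are preserved, and let $S_j$ be as in \ref{F4}. Each $S_{j-1}$ meets a $K$--translate of $S_j$. So there are $g_j\in G$ and $(R_{j-1},p_j,R_j)\in\mc E$, for $j\in\mathbb Z/l$, so that $S_j=g_jR_j$ and $g_{j-1}p_jR_j$ is a $K$--translate of $S_j$. Hence $\ov{g_j}=\ov{g_{j-1}p_jt_j}$ for some $t_j\in Q_j$, and $p_1t_1\cdots p_lt_l\in K$. After multiplying one $t_j$ by an element of $K\cap Q_j$, we have $t_j\in\Sigma_j$. Then $S_{j-1}$ meets $g_{j-1}p_jt_jp_{j+1}R_{j+1}$, which is a $K$--translate of $S_{j+1}$.
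\end{proof}

\begin{proof}[Proof of Theorem \ref{t:faithful}]
Apply Theorem \ref{t:cosets} to the inequations from Lemmas \ref{l:pairs}--\ref{l:cycles}, together with the inequations $1\notin gG_0$, one for each coset $gG_0\ne G_0$. The kernel of the resulting finite quotient is $n$--faithful and is contained in $G_0$.
\end{proof}

\section{Dehn filling}\label{s:filling}

It remains to prove Theorem \ref{t:cosets}. Our application starts from a virtually free group, but the intermediate quotients need not be virtually free. This is why the theorem is stated for hyperbolic groups.

\subsection{Fillings and cusped spaces}
We use the terminology of \cite[Section 6]{GM}. Let $(G,\mc P)$ be relatively hyperbolic. A \emph{filling} is a quotient $\ov G=G/K$, where $K$ is the normal closure of a choice of subgroups $N_P\lhd P$, for $P\in\mc P$. A statement holds for \emph{sufficiently long} fillings if it holds whenever the $N_P$ avoid a certain finite set of nontrivial elements. A subgroup $Q$ is \emph{full} if each infinite intersection $Q\cap gPg^{-1}$ has finite index in $gPg^{-1}$. For a family $\mc Q$ of subgroups, a filling is a \emph{$\mc Q$--filling} if $gN_Pg^{-1}\le Q$ whenever $Q\in\mc Q$ and $Q\cap gPg^{-1}$ is infinite.

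The \emph{cusped space} $X$ of $(G,\mc P)$ is a locally finite hyperbolic graph, obtained from a Cayley graph by attaching a combinatorial horoball to each coset of each $P\in\mc P$ \cite{GM08}. The \emph{depth} of a vertex is its distance from $G$. The cusped space of a filling is $K\backslash X$, apart from loops. For a relatively quasi-convex subgroup $Q$, let $Y_Q\subseteq X$ be the image of the vertex set of the cusped space of $Q$ \cite[Section 2]{GM21}. It contains $Q$, and by its construction there is a constant $c$ so that each vertex of $Y_Q$ of depth $t$ is within $t+c$ of $Q$.

We rely on the following three results.

\begin{theorem}[{Groves--Manning \cite[Theorem 6.5]{GM}}]\label{t:GM}
Let $\mc Q$ be a family of full relatively quasi-convex subgroups of $(G,\mc P)$. A true statement \eqref{eq:ineq} with all $Q_j\in\mc Q$ is preserved by all sufficiently long $\mc Q$--fillings.
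\end{theorem}

\begin{theorem}[{Wise \cite[Chapter 12]{Wise}; see also \cite[Corollary 2.8]{AGM16}}]\label{t:MSQT}
Suppose that $G$ is hyperbolic and virtually special, and that $(G,\mc P)$ is relatively hyperbolic. There are finite-index subgroups $\dot P\le P$ so that, if each $N_P$ is a finite-index subgroup of $\dot P$, then $\ov G$ is hyperbolic and virtually special.
\end{theorem}

\begin{proposition}[{\cite[Proposition 2.2, Lemma 3.7 and Proposition 4.5]{GM21}}]\label{p:uniform}
Let $\mc Q$ be a finite family of relatively quasi-convex subgroups. There is a constant $\lambda$ so that, for all sufficiently long $\mc Q$--fillings and all $Q\in\mc Q$, the space $K\backslash X$ is $\lambda$--hyperbolic, the subgroup $\ov Q$ is relatively quasi-convex, and geodesics with endpoints in $\ov Q$ stay within $\lambda$ of $\ov{Y_Q}$.
\end{proposition}

When the peripheral subgroups are finite, relatively quasi-convex subgroups are quasi-convex \cite[Section 3]{AGM09}.

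\subsection{Reducing the height}
Let $\mc Q=(Q_1,\dots,Q_m)$ be a family of quasi-convex subgroups of a hyperbolic group $G$. Its \emph{height} is the largest size of a subset of $\bigsqcup_iG/Q_i$ whose pointwise stabilizer is infinite, or $0$ if all the $Q_i$ are finite. The height is finite by \cite{GMRS}.

If the height $h$ is positive, then $\mc Q$ induces a peripheral structure $\mc P$ on $G$ \cite[Definition 6.2 and Lemma 6.4]{GM}. Its members represent the conjugacy classes of commensurators of minimal infinite intersections of conjugates of the $Q_i$. The pair $(G,\mc P)$ is relatively hyperbolic, and each $Q_i$ is full and relatively quasi-convex. If $h$ distinct cosets have infinite pointwise stabilizer, then that stabilizer is a minimal infinite intersection, so it is conjugate into a member of $\mc P$.

The next result is the analogue of \cite[Theorem 6.9]{GM} for an arbitrary family. The decrease in height goes back to \cite{AGM09}. We include a short proof of it, based on Theorem \ref{t:GM}.

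\begin{proposition}\label{p:step}
Let $G$ be hyperbolic and virtually special, and let $\mc Q$ be a finite family of quasi-convex subgroups of height $h>0$. Any finite set of inequations whose subgroups lie in $\mc Q$ is preserved by a quotient $\ov G$ so that
\begin{enumerate}
\item $\ov G$ is hyperbolic and virtually special;
\item each $\ov{Q_i}$ is quasi-convex in $\ov G$; and
\item the family $(\ov{Q_1},\dots,\ov{Q_m})$ has height less than $h$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $\mc P$ be the induced peripheral structure, and let $X$, $c$ and $\lambda$ be as above, with $c$ chosen to work for all the $Q_i$. Let $F$ be the finite set of elements of $G$ within $6\lambda+c+2$ of $1$ in $X$. Let $\mc R$ be the finite set of intersections of one or more of the subgroups $fQ_if^{-1}$, for $f\in F$.

The members of $\mc R$ are quasi-convex in $G$. They are therefore undistorted, and so relatively quasi-convex \cite[Theorem 1.5]{Hruska}. It is immediate from the definitions that they are full, and that every $\mc Q$--filling is an $\mc R$--filling. To the given inequations we add
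\[ 1\notin \bigl(R\smallsetminus(R\cap R')\bigr)\,R'\qquad (R,R'\in\mc R). \]
In a quotient which preserves these, we have
\begin{equation}\label{eq:intersections}
\ov R\cap\ov{R'}=\ov{R\cap R'}\qquad (R,R'\in\mc R).
\end{equation}

Fix $P\in\mc P$. Each infinite intersection $P\cap gQ_ig^{-1}$ has finite index in $P$, so such intersections arise from at most $h$ cosets $gQ_i$. Since $P$ is residually finite, we can choose a finite-index normal subgroup $N_P$ of $P$ which lies in all these intersections, lies in $\dot P$, and avoids any given finite set of nontrivial elements. We thus obtain a $\mc Q$--filling $\ov G$ to which Theorems \ref{t:GM} and \ref{t:MSQT} and Proposition \ref{p:uniform} all apply, and in which each $P$ has finite image. It preserves all the inequations and satisfies the first two conclusions.

Suppose that $h$ distinct elements of $\bigsqcup_i\ov G/\ov{Q_i}$ have infinite pointwise stabilizer. Since $\ov G$ is hyperbolic, this stabilizer contains an element $z$ of infinite order. The horoballs of $K\backslash X$ are attached along finite sets, so $z$ acts loxodromically on $K\backslash X$. A geodesic line joining its fixed points cannot stay in one horoball, so it contains a vertex of depth $0$. After translating the cosets and conjugating $z$, we may assume that this vertex is $1$.

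Let $g\ov{Q_i}$ be one of the $h$ cosets. It contains $z^sg$ for every integer $s$. For large $s$, a geodesic from $z^{-s}g$ to $z^sg$ has a vertex within $2\lambda+1$ of $1$. Hence $g\ov{Y_{Q_i}}$ has a vertex within $3\lambda+1$ of $1$. That vertex has depth at most $3\lambda+1$, so $g\ov{Q_i}$ comes within $6\lambda+c+2$ of $1$. Lifting a shortest path to $X$, we see that $g\ov{Q_i}$ is the image of $fQ_i$ for some $f\in F$.

The $h$ cosets are therefore the images of $h$ distinct cosets $fQ_i$ with $f\in F$. By repeated use of \eqref{eq:intersections}, their pointwise stabilizer in $\ov G$ is the image of the pointwise stabilizer of these cosets in $G$. The latter group is finite or conjugate into a member of $\mc P$, so its image is finite. This contradiction proves the third conclusion.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:cosets}]
We argue by induction on the height of the family of all subgroups which occur in the given inequations. If the height is $0$, then the right-hand sides are finite sets of nontrivial elements. By residual finiteness, some finite-index normal subgroup avoids all of them, and the quotient by this subgroup preserves the inequations.

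If the height is positive, apply Proposition \ref{p:step}. The images of the given statements are inequations in a virtually special hyperbolic group $\ov G$, and their subgroups form a family of smaller height. By induction they are preserved by a finite quotient of $\ov G$, which is the required quotient of $G$.
\end{proof}

\end{document}
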